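# The Kottwitz conjecture for unitary, symplectic and odd orthogonal groups over arbitrary p-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kottwitz conjecture, with the Weil group action and the endoscopic labelling of L-packets, for pure inner forms of unitary, symplectic and odd special orthogonal groups. The p-adic field and the cocharacter are arbitrary. We deduce the conjecture for unitary similitude groups of any rank and ramification. We also prove that the Fargues–Scholze parameters for $\mathrm{Sp}_{2n}$ agree with Arthur's. The argument is local: it compares Hecke operators with Jacquet modules on a larger group.

## 1. Introduction

### 1.1 Results

Let $F/\mathbb Q_p$ be finite, with $p$ arbitrary. Fix $\ell\ne p$ and $\overline{\mathbb Q}_\ell\cong\mathbb C$, and use the positive square root of $p$. Let $G$ be one of:

- split $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n+1}$, in which case we put $E=F$;
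- the quasi-split $\mathrm U_n$ for any quadratic extension $E/F$, with conjugation $c$.

Let $\mathrm{Std}$ be the standard representation of $\widehat G\times W_E$.

A $G$-bundle is a vector bundle with a perfect form on the Fargues–Fontaine curve of $E$, oriented in the orthogonal case. It is basic exactly when the vector bundle is semistable. It is then $V\otimes\mathcal O$ for a symplectic, quadratic or Hermitian space $V$, and the groups $G_V$ are the pure inner forms of $G$. We regard a representation of $G_V(F)$ as a sheaf on $\mathrm{Bun}_G$ by extension by zero. We write $A|_V$ for restriction to this stratum.

For a discrete parameter $\psi$, decompose $\mathrm{Std}\circ\psi=\bigoplus_i\psi_i$ into irreducibles. The centralizer $S_\psi$ consists of the elements of $\widehat G$ that act on each $\psi_i$ by a sign. These signs are characters $\chi_i$ which generate $X^*(S_\psi)$. The endoscopic classification attaches to each $\varepsilon\in X^*(S_\psi)$ a discrete series representation $\pi(\psi,\varepsilon)$ of some $G_V(F)$. A discrete parameter trivial on $\mathrm{SL}_2$ is *supercuspidal*.

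For $F'/F$ finite and an algebraic representation $r$ of $\widehat G\rtimes W_{F'}$, let $T_r$ be the Hecke operator of [FS], normalized as in [BMHN]. Thus for $\mathrm{GL}_d$ the standard operator $T_{\mathrm{std}}$ raises the degree of bundles by one.

**Theorem A.** For every supercuspidal $\varphi$ and all $\varepsilon$ and $r$, there is a $W_{F'}$-equivariant isomorphism
$$T_r\,\pi(\varphi,\varepsilon)\cong\bigoplus_{\chi\in X^*(S_\varphi)}\pi(\varphi,\varepsilon\chi^{-1})\boxtimes\mathrm{Hom}_{S_\varphi}(\chi,r\circ\varphi).\tag{1}$$

Stalks of Hecke operators compute the cohomology of local shtuka spaces ([FS, IX.3], [HKW, 6.4.5]). Hence, for every cocharacter $\mu$, basic $b\in B(G_V,\mu)$, and $\pi(\varphi,\varepsilon)$ a representation of the inner form attached to $b$,
$$R\Gamma(G_V,b,\mu)[\pi(\varphi,\varepsilon)]\cong\bigoplus_{\pi(\varphi,\varepsilon')\in\Pi_\varphi(G_V)}\pi(\varphi,\varepsilon')\boxtimes\mathrm{Hom}_{S_\varphi}(\varepsilon\varepsilon'^{-1},r_\mu\circ\varphi).\tag{2}$$
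The shift and Tate twist are absorbed in the Satake sheaf. So (2) is the Kottwitz conjecture [HKW, 1.0.1], together with concentration in the middle degree. (In [BMN], $b\in B(G,-\mu)$, so $r_{-\mu}$ appears there.)

**Theorem B.** For every irreducible smooth representation $\pi$ of $G_V(F)$, the Fargues–Scholze parameter $\varphi^{\mathrm{FS}}_\pi$ is the semisimplification of the classical parameter.

Now let $G=\mathrm U_n$ and $\mathbb Q_p\subset F_0\subset F$. Let $\widetilde G\subset\mathrm{Res}_{F/F_0}\mathrm{GU}_n$ be the subgroup with similitude factor in $\mathbb G_m$.

**Theorem C.** Let $\tilde\varphi$ be a supercuspidal parameter of $\widetilde G$. Restriction to the unitary group and the centre labels the irreducible representations of the basic forms $\widetilde G_b(F_0)$ with Fargues–Scholze parameter $\tilde\varphi$ bijectively by $X^*(S_{\tilde\varphi})$. With these labels, (1) and (2) hold for $\widetilde G$ and its basic forms.

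For $F_0=\mathbb Q_p$, this computes the supercuspidal-parameter part of the cohomology of the basic unitary PEL Rapoport–Zink spaces attached to $E/F$, by [SW, §24.3]. The main theorem of [BMN] is the case $F=\mathbb Q_p$, $E$ unramified, $n$ odd and $\mu$ of PEL type, taken in the Grothendieck group.

For even $n$, the Fargues–Scholze parameter is used only to choose between two quadratic twists of a packet. I do not prove endoscopic character identities for even similitude groups. Even orthogonal groups and non-pure inner forms of $\mathrm{Sp}_{2n}$ are not treated.

### 1.2 Previous results

- Bertoloni Meli–Nguyen [BMN] proved the case just described. Bertoloni Meli–Hamann–Nguyen [BMHN] obtained (1) for the same groups, and for the corresponding unitary groups when $p>2$.
- Hansen–Kaletha–Weinstein [HKW] proved a version for general groups that ignores the Weil action.
- Peng [Pen] treated unitary and special orthogonal groups with unramified splitting field, for $F/\mathbb Q_p$ unramified and $p>2$. He obtained (2) up to an undetermined reparametrization of the packet. He removes it under a hypothesis on Shimura varieties, which gives the exact result for special orthogonal groups over $\mathbb Q_p$.
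- Daniels–van Hoften–Kim–Zhang [DvHKZ], extending [Ham1], [BMHN] and [Pen], proved compatibility of parameters over any $F$ for unitary and orthogonal groups and for $\mathrm{GSp}_4$. They explain why their method fails in type $C_n$ for $n\geq3$.
- The unramifiedness hypotheses in [Pen] come from $p$-adic uniformization, which Shen–Wu [ShW] have recently extended. I have not seen the full text of that paper. Its applications may overlap with the unitary and orthogonal cases here.

The new results are Theorems A and B for $\mathrm{Sp}_{2n}$ in all ranks, and the exact formulas (1) and (2) for the other groups with no reparametrization and no condition on $p$, $F$ or $E$. For unitary and odd orthogonal groups, Theorem B is a local reproof of a result of [DvHKZ].

### 1.3 Method

Let $\varphi_i$ be a constituent of $\varphi$, of dimension $d$. Replace it by $\varphi_i\boxtimes S_3$, where $S_a$ is the $a$-dimensional irreducible representation of $\mathrm{SL}_2$. A multiplicity in the formula of [HKW] then changes from $d$ to $3d$. We show that the difference can only come from one geometric constant term. That term is computed by Weil group cohomology, and it vanishes unless a twist of $\varphi_i$ occurs in the predicted place.

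Lemma 3.2 follows an argument of Braverman–Gaitsgory [BG]. Lemmas 3.3 and 3.4 are variants of Boyer's trick [Boy]. The space in Lemma 3.5 is an analogue of a Zastava space [BFGM]. A link between geometric Eisenstein series and reducibility appears in [Ham2]. The use of the spectral action, and of [HKW] to move within a packet, follows [Ham1] and [BMHN].

## 2. Results used

We use the local classification and its endoscopic character identities [Art, Mok, KMSW, MR, Ish]. As in the work cited above, this rests on the twisted weighted fundamental lemma; see [AGIKMS].

For a supercuspidal representation $\rho$ of $\mathrm{GL}_d(E)$, let $\varphi_\rho$ be its parameter and put $\rho_s=\rho\,|\det|_E^s$. The symbol $\rtimes$ denotes normalized parabolic induction.

**(M) Jacquet modules** ([Moe], [Xu, Theorem 3.3 and §7], [MR, §3.4]).

1. Let $\varphi$ be supercuspidal. Then every $\pi(\varphi,\varepsilon)$ is supercuspidal. Let $\varphi'$ be obtained by replacing a constituent $\varphi_\rho$ by $\varphi_\rho\boxtimes S_3$, so that $S_{\varphi'}=S_\varphi$. Then, for compatible Whittaker data, $\pi(\varphi',\varepsilon)$ embeds in $\rho_1\rtimes\pi(\varphi,\varepsilon)$.
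2. Suppose a discrete $\psi$ contains $\varphi_\rho\boxtimes S_a$ with $a\ge2$. Then some $\pi(\psi,\varepsilon)$ embeds in $\rho_{(a-1)/2}\rtimes\pi_-$, where the parameter of $\pi_-$ has $S_{a-2}$ in place of this $S_a$.

**(H) The weak Kottwitz conjecture** ([HKW, Theorem 1.0.2 and Appendix C]). For $\psi$ discrete,
$$[T_{\mathrm{Std}}\pi(\psi,\varepsilon)|_V]\equiv\sum_i\dim\psi_i\,[\pi(\psi,\varepsilon\chi_i)|_V]$$
in the rational Grothendieck group, modulo properly induced representations.

The proof uses the classification only for the two pure inner forms involved. The result is stated there for $*$-extensions. Our version follows by Verdier duality, since the underlying identity of elliptic characters [HKW, 6.5.2] is invariant under $g\mapsto g^{-1}$.

**(F) Fargues–Scholze theory.**

1. The parameter $\varphi^{\mathrm{FS}}$ is the usual one for tori and $\mathrm{GL}_d$. It is compatible with parabolic induction, twists, central characters, contragredients, products, Weil restriction, and maps inducing isomorphisms of adjoint groups [FS, I.9.6]. Hecke operators preserve it.

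2. Every irreducible $W_{F'}$-constituent of the cohomology of a basic stalk of $T_r\pi$ occurs in $r\circ\varphi^{\mathrm{FS}}_\pi$.

   This is Koshikawa's argument [Kos], which we recall. Under the spectral action, $T_r$ is given by a vector bundle with $W_{F'}$-action. By Cayley–Hamilton, any $a\in\overline{\mathbb Q}_\ell[W_{F'}]$ acting on $T_r\pi$ satisfies its characteristic polynomial on $r\circ\varphi^{\mathrm{FS}}_\pi$. Given any other irreducible representation, choose $a$ acting by $1$ on it and by $0$ on $r\circ\varphi^{\mathrm{FS}}_\pi$.

3. ([FS, X.2].) The unramified twists of a supercuspidal $\varphi$ form a connected component of the stack of parameters. Sheaves in the corresponding summand are supported on basic strata, so their $!$- and $*$-extensions agree. For our $G$, the compact objects in this summand are finite sums of shifts of irreducible supercuspidal representations. There are autoequivalences $\mathrm{Act}_\chi$, multiplicative in $\chi$, with
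$$T_rA\cong\bigoplus_\chi\mathrm{Act}_\chi A\boxtimes\mathrm{Hom}_{S_\varphi}(\chi,r\circ\varphi).\tag{3}$$

## 3. Hecke operators and Jacquet modules

### 3.1 Statement

For $a=1,2$, fix a space $V_a$ and an irreducible supercuspidal representation $\pi_a$ of $G_a=G_{V_a}(F)$. Fix an irreducible conjugate self-dual supercuspidal representation $\rho$ of $\mathrm{GL}_d(E)$.

Put $X=E^d$ and $V_a'=X\oplus V_a\oplus X^*$, with $X,X^*$ dual isotropic subspaces. Let $G'$ be the corresponding larger quasi-split group, and put $G'_a=G'_{V_a'}(F)$. Let $P_a\subset G_a'$ be the stabilizer of $X$, with Levi quotient $M_a=\mathrm{GL}_d(E)\times G_a$ and normalized Jacquet functor $\mathrm{Jac}$.

Write $T$ and $T'$ for $T_{\mathrm{Std}}$ on $\mathrm{Bun}_G$ and $\mathrm{Bun}_{G'}$. Define the finite-dimensional graded $W_E$-representation
$$K=K(\pi_1,\pi_2)=\mathrm{Hom}_{G_2}\big(\pi_2,H^*(T\pi_1|_{V_2})\big),$$
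with Euler characteristic $\mathrm{eu}(K)$. Put $K^+=K\oplus\mathbf 1$ if $G$ is symplectic and $\pi_1\cong\pi_2$. Otherwise put $K^+=K$. In this section and the next, a *twist* means a twist by $|\cdot|^t$ with $t\in\frac12\mathbb Z$.

For a virtual representation $\Pi$ of $G_2'$, put
$$\lambda(\Pi)=[\mathrm{Jac}\,\Pi:\rho_1\boxtimes\pi_2]-[\mathrm{Jac}\,\Pi:\rho_{-1}\boxtimes\pi_2].$$

**Proposition 3.1.** Suppose that $\rho_1\rtimes\pi_1$ is reducible, with irreducible subrepresentation $\delta$. If no twist of $\varphi_\rho$ is a constituent of $K^+$, then
$$\lambda(T'\delta|_{V_2'})=\mathrm{eu}(K).$$

Put $I_\pm=\rho_{\pm1}\rtimes\pi_1$. Both have Jacquet module $\rho_1\boxtimes\pi_1+\rho_{-1}\boxtimes\pi_1$. By Frobenius reciprocity, $\mathrm{Jac}\,\delta=\rho_1\boxtimes\pi_1$, and there are exact sequences
$$0\to\delta\to I_+\to J\to0,\qquad0\to J\to I_-\to\delta\to0.\tag{4}$$

### 3.2 Coefficients

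Let $\Lambda$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$. The representations $\rho,\pi_1,\pi_2$ have central characters of finite order. So all the representations above have admissible $\Lambda$-lattices, which are finitely generated and unique up to commensurability [Vig, II.4–5]. We choose lattices and denote them by the same letters. Coinvariants under unipotent groups are exact, so a lattice in a supercuspidal representation has zero Jacquet modules, as do its reductions.

We use $\ell$-adically complete étale sheaves of $\Lambda$-modules. The sheaf operations are those of [Sch, GHW, HHS] modulo $\ell^m$, passed to the limit. Vanishing may be checked modulo the maximal ideal. Put $\langle A,B\rangle=R\Gamma_c(A\otimes B)$. On a classifying stack this is completed group homology.

Call a complex on a classifying stack *admissible* if it is the completion of a bounded complex of smooth representations whose invariants under open pro-$p$ subgroups are perfect. The smooth complex is recovered as the colimit of these invariants, so it has a rationalization $A_{\mathbb Q}$. Jacquet functors [DHKM, §1] and Hecke operators between basic strata [FS, IX.2.2] preserve admissibility and commute with rationalization.

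We use two further facts.

**(a)** If $A$ is admissible on $[*/M_2]$ and $\sigma=\rho_t\boxtimes\pi_2$, then $\langle A,\sigma^\vee\rangle[1/\ell]$ is bounded. It vanishes if and only if $\sigma$ is not a subquotient of $H^*(A_{\mathbb Q})$.

Indeed, let $\varpi$ be a central uniformizer and $U$ a small open pro-$p$ subgroup. Rationally, $\sigma^\vee$ is a summand of the compact induction of a character of $U\varpi^{\mathbb Z}$ trivial on $U$. By finite generation, the lattice is a retract up to a power of $\ell$. Pairing $A$ with this compact induction gives the cone of an endomorphism of the perfect complex $A^U$, which completion does not change. So $\langle A,\sigma^\vee\rangle[1/\ell]$ is bounded and equals the ordinary homology of $A_{\mathbb Q}\otimes\sigma^\vee$. Only the generalized $\sigma$-isotypic summand of $H^*(A_{\mathbb Q})$ contributes. If that summand is nonzero, its top degree contributes nonzero coinvariants.

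**(b)** Over a geometric point, $\mathrm{Hom}(\mathcal O(-1/m),\mathcal O^k)$ is a perfectoid open polydisc [FS, II.2.5]. Its compactly supported cohomology is free of rank one in a single degree. Translations act trivially on it, also in families.

### 3.3 Reduction to one constant term

Let $P\subset G'$ be the parabolic with Levi $M=\mathrm{Res}_{E/F}\mathrm{GL}_d\times G$. The stack $\mathrm{Bun}_P$ classifies $G'$-bundles $\mathcal E$ with an isotropic subbundle $\mathcal X$ of rank $d$. Let $\mathfrak p$ and $\mathfrak q$ send this pair to $\mathcal E$ and to $(\mathcal X,\mathcal X^\perp/\mathcal X)$. Put $\mathrm{CT}=\mathfrak q_!\mathfrak p^*$.

**Lemma 3.2.** Fix the leg of the Hecke operators. Then $\mathrm{CT}(T'A)$ has a finite filtration with graded pieces $T_k\mathrm{CT}(A)[n_k]$, for $k=1,0,-1$. Here $T_0=1\boxtimes T$ and $n_0=0$. The operators $T_{\pm1}$ are elementary Hecke operators on the $\mathrm{GL}_d$ factor, changing the degree by $\pm1$.

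*Proof.* By base change, $\mathrm{CT}(T'A)$ is a pushforward from the stack of modifications $\mathcal E_1\dashrightarrow\mathcal E_2$ with a $P$-reduction of $\mathcal E_2$. Saturation gives a reduction of $\mathcal E_1$ at each point. This stratifies the stack by pieces of the Hecke stack of $P$, indexed by components of $\mathrm{Gr}_M$ [FS, VI.3].

On each piece, first push forward to the stack which remembers the first $P$-bundle and the modification of $M$-bundles. This map is a twisted form of $\mathrm{Gr}_P\to\mathrm{Gr}_M$, and $A$ is pulled back from its target. By geometric Satake [FS, VI.7.13 and VI.11], the Satake sheaf pushes forward to that of
$$\mathrm{Std}|_{\widehat M}=\mathrm{std}\oplus\mathrm{Std}\oplus\mathrm{std}^\vee.$$
The shift on each component is given by pairing with the sum of the roots in the unipotent radical of $P$. It is zero on the middle summand. Base change along $\mathfrak q$ finishes the proof. ∎

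Consider the following open strata of $\mathrm{Bun}_M$:
$$y_0=(\mathcal O^d,V_2\otimes\mathcal O),\qquad y_1=(\mathcal O(-1/d),V_2\otimes\mathcal O).$$
Let $\Pi$ be an admissible lattice for $G_1'$. A trivial bundle has no subbundle of positive degree, and its subbundles of degree zero come from $E$-subspaces. So $\mathrm{CT}(\Pi)$ vanishes where $\deg\mathcal X>0$. Where $\deg\mathcal X=0$, it is the extension by zero of $\mathrm{Jac}\,\Pi\otimes|\det|^{s_0}$, for a half-integer $s_0$ depending only on the dimensions. Likewise,
$$\mathrm{CT}(T'\Pi)|_{y_0}=\mathrm{Jac}(T'\Pi|_{V_2'})\otimes|\det|^{s_0}.$$

The piece $k=-1$ of Lemma 3.2 therefore vanishes on $y_0$. The two-step filtration shows that
$$R(\Pi)=T_1\mathrm{CT}(\Pi)|_{y_0}$$
is admissible. For $\Pi=\delta$, the piece $k=0$ contributes $\rho_1\boxtimes(T\pi_1|_{V_2})$ to the normalized Jacquet module, and so contributes $\mathrm{eu}(K)$ to $\lambda$.

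By (a), it remains to show, for each $t\in\frac12\mathbb Z$, that
$$\Phi(\Pi)=\langle R(\Pi),\rho_t^\vee\boxtimes\pi_2^\vee\rangle[1/\ell]$$
vanishes for $\Pi=\delta$. This complex does not depend on the lattice. If $\Phi(I_+)=\Phi(I_-)=0$, then (4) gives $\Phi(\delta)\cong\Phi(\delta)[2]$, and boundedness forces $\Phi(\delta)=0$.

So it suffices to prove $\Phi(I)=0$, where $I$ is the unnormalized induction of $\sigma_1=\rho_s\boxtimes\pi_1$ and $s\in\frac12\mathbb Z$.

By the projection formula we may move $T_1$ to the other side of the pairing. There it replaces $\rho_t^\vee$ by $\mathcal F=T_{\mathrm{std}^\vee}(\rho_t^\vee)$.

**Lemma 3.3.** The sheaf $\mathcal F$ is supported at $\mathcal O(-1/d)$.

*Proof.* Consider the space of injections $\mathcal Y\to\mathcal O^d$ with cokernel of length one at the leg. Up to shift, the stalk of $\mathcal F$ at $\mathcal Y$ is the pairing of its compactly supported cohomology with $\rho_t^\vee$.

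If this space is nonempty, then $\mathcal Y\cong\mathcal O^k\oplus\mathcal O(-1/(d-k))$ with $0\le k<d$. Suppose $k>0$. The space is induced from the proper parabolic stabilizing the image $U\subset E^d$ of $H^0(\mathcal Y)$. For fixed $U$, it is a fibration in polydiscs $\mathrm{Hom}(\mathcal O(-1/(d-k)),U\otimes\mathcal O)$. The unipotent radical acts trivially on the base and by translations on the fibres. By (b) and cuspidality of $\rho$, the pairing vanishes. ∎

Let $\mathcal Z$ be the stack of triples $(\mathcal E,\mathcal X,\mathcal Y)$, where $(\mathcal E,\mathcal X)\in[*/P_1]$ and $(\mathcal E,\mathcal Y)\in\mathfrak q^{-1}(y_1)$. It has projections $\mathrm{pr}_1$ to $[*/M_1]$ and $\mathrm{pr}_2$ to $y_1$. Lemma 3.3 and base change give
$$\Phi(I)=R\Gamma_c\big(\mathcal Z,\ \mathrm{pr}_1^*\sigma_1\otimes\mathrm{pr}_2^*(\mathcal F\boxtimes\pi_2^\vee)\big)[1/\ell].\tag{5}$$

Write $\dagger$ for the conjugate dual. At a geometric point, identify $\mathcal X=X\otimes\mathcal O$ and put
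$$X_0=\ker\big(X\to H^0(\mathcal Y^\dagger)\big).$$
Grassmannians of $X$ are compact, and the vanishing of a section is a closed condition. So $\dim X_0$ is upper semicontinuous, and $X_0$ varies continuously on the locus $\mathcal Z_k$ where $\dim X_0=k$. These loci stratify $\mathcal Z$, and $\mathcal Z_0$ is open.

### 3.4 The degenerate strata

**Lemma 3.4.** For $k>0$, the stratum $\mathcal Z_k$ contributes zero to (5).

*Proof.* We may reduce modulo the maximal ideal of $\Lambda$. Fix $X_0\subset X$ of dimension $k$, with stabilizer $P_0\subset P_1$. Then $\mathcal Z_k=[Y/P_0]$, where $Y$ parametrizes the subbundles $\mathcal Y\subset V_1'\otimes\mathcal O$ as above with kernel exactly $X_0$. Put $\overline V=X_0^\perp/X_0$ and $\overline X=X/X_0$.

The map $X_0\otimes\mathcal O\to\mathcal Y^\perp/\mathcal Y$ is a map of trivial bundles. It is injective on sections because $H^0(\mathcal Y)=0$. So it is the inclusion of an isotropic subbundle. Consequently $\mathcal Y$ maps isomorphically onto a subbundle $\overline{\mathcal Y}\subset\overline V\otimes\mathcal O$.

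Let $N_0\subset P_0$ be the normal subgroup acting trivially on $X$ and on $\overline V$. It lies in the unipotent radical of $P_1$. Map $\mathcal Z_k$ to the stack of subbundles $\overline{\mathcal Y}$ modulo $P_0/N_0$. Both $\sigma_1$ and $\mathcal F$ are pulled back along this map. So it suffices to prove, for each nonempty geometric fibre, that
$$R\Gamma_c([Y_{\overline{\mathcal Y}}/N_0],\pi_2^\vee)=0.\tag{6}$$

Split $X_0^\perp=X_0\oplus\overline V$. Put $\mathcal W=\overline{\mathcal Y}^\perp\subset\overline V\otimes\mathcal O$. Then $\mathcal W/\overline{\mathcal Y}$ is a trivial bundle $\overline V_2\otimes\mathcal O$, and we may identify $V_2=X_0\oplus\overline V_2\oplus X_0^*$.

The lifts $\mathcal Y$ are the graphs of maps $g:\overline{\mathcal Y}\to X_0\otimes\mathcal O$. Every $g$ occurs, because an extension of trivial bundles is trivial and the pairing with $X$ does not depend on $g$. The orthogonal of $X_0$ in $\mathcal Y^\perp/\mathcal Y$ is
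$$\mathcal U=\big((X_0\otimes\mathcal O)\oplus\mathcal W\big)/\mathrm{graph}(g).$$

Let $N_2$ be the unipotent radical of the stabilizer of $X_0$ in $G_2$. This stabilizer is a proper parabolic. Let $Y^\sharp\to Y_{\overline{\mathcal Y}}$ be the $N_2$-torsor of isometries $V_2\otimes\mathcal O\cong\mathcal Y^\perp/\mathcal Y$ inducing the identity on $X_0$ and on the subquotient $\overline V_2$. The left side of (6) is
$$\big(R\Gamma_c(Y^\sharp)\otimes\pi_2^\vee\big)_{N_0\times N_2}.$$

Let $A_0\subset N_0$ and $A_2\subset N_2$ be the subgroups acting trivially on the orthogonal of $X_0$. Both are the group of skew-adjoint maps $X_0^*\to X_0$, and $A_0$ acts on $Y^\sharp$ as $A_2$ does. So taking $A_0$-coinvariants replaces $Y^\sharp$ by $Y^\sharp/A_2$.

This quotient parametrizes $g$ together with a retraction $\mathcal U\to X_0\otimes\mathcal O$. Such a retraction is the same as an extension of $g$ to $\mathcal W$. Hence
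$$Y^\sharp/A_2=\mathrm{Hom}(\mathcal W,X_0\otimes\mathcal O).$$
The groups $N_0/A_0=\mathrm{Hom}_E(\overline V/\overline X,X_0)$ and $N_2/A_2=\mathrm{Hom}_E(\overline V_2,X_0)$ act on it by translations.

The bundle $\mathcal W$ has degree $-1$ and lies in a trivial bundle. So $\mathcal W\cong(W_0\otimes\mathcal O)\oplus\mathcal O(-1/m)$, where $W_0=H^0(\mathcal W)\subset\overline V$. By (b), the cohomology of $Y^\sharp/A_2$ is a shift of $C_c^\infty(\mathrm{Hom}_E(W_0,X_0))$.

Since $X_0$ is the whole kernel, $W_0\cap\overline X=0$. Thus $N_0$ acts transitively on $\mathrm{Hom}_E(W_0,X_0)$. The $N_0$-coinvariants have rank one, given by Haar integration, and $N_2$ acts trivially on them. So the left side of (6) is a shift of $(\pi_2^\vee)_{N_2}=0$. ∎

### 3.5 The open stratum

On $\mathcal Z_0$, the map $\mathcal X\to\mathcal Y^\dagger\cong\mathcal O(1/d)$ is injective at each geometric point. Otherwise its image would have rank less than $d$. It would have degree $\le0$ by stability, and degree $\ge0$ as a quotient of $\mathcal O^d$. The kernel would then have degree zero and come from a nonzero subspace of $X$.

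So $\mathcal Y\to\mathcal X^\dagger$ is injective, with cokernel a line bundle on a divisor $x\in\mathrm{Div}^1_E$. Away from $x$ and its conjugate,
$$\mathcal E=\mathcal X\oplus(\mathcal X^\perp\cap\mathcal Y^\perp)\oplus\mathcal Y.$$
This gives a modification from $\mathcal V_1=\mathcal X^\perp/\mathcal X$ to $\mathcal V_2=\mathcal Y^\perp/\mathcal Y$. In the orthogonal case we multiply it by $(-1)^d$ to match orientations, which changes no lattice.

Let $\mathcal H$ be the stack of data $(x,\ \mathcal Y\subset\mathcal X^\dagger,\ \mathcal V_1\dashrightarrow\mathcal V_2)$, with the bundles in the given strata and the last modification in the support of $T$. It is a product over $\mathrm{Div}^1_E$ of two Hecke correspondences. The support of $T$ is one minuscule Schubert cell, except for $\mathrm{Sp}_{2n}$. There it is the union of the cell of $(1,0,\dots,0)$ and the trivial modification.

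**Lemma 3.5.** This construction defines a map $h:\mathcal Z_0\to\mathcal H$, which is a $\mathbb G_m$-torsor over each Schubert cell.

*Proof.* Work locally on the base. Let $B^+$ be the completed ring along $x$, let $z$ be an equation of $x$, and put $B=B^+[1/z]$. The decomposition above gives a $B$-module $X_B\oplus V_B\oplus Y_B$. Write $L_X,L_Y,L_1,L_2$ for the lattices of $\mathcal X,\mathcal Y,\mathcal V_1,\mathcal V_2$. Write $L_X^\dagger\subset Y_B$ and $L_Y^\dagger\subset X_B$ for those of $\mathcal X^\dagger$ and $\mathcal Y^\dagger$.

By Beauville–Laszlo gluing, we must classify the self-dual lattices $L$ inducing these. The glued bundle is automatically $V_1'\otimes\mathcal O$ at each point, being an extension of $\mathcal X$, $\mathcal V_1$ and $\mathcal X^\dagger$.

*Unitary case.* The divisors $x$ and $cx$ are disjoint, so a self-dual lattice along their union is an arbitrary lattice $L$ at $x$. The map $\mathcal Y\to\mathcal X^\dagger$ is an isomorphism at $cx$, so $L_Y^\dagger=L_X$. Hence $L=L_X\oplus L'$, where $L'=L\cap(V_B\oplus Y_B)$.

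The lattice $L'$ meets the two summands in $L_1$ and $L_Y$, and projects onto $L_2$ and $L_X^\dagger$. So it corresponds to the graph of an arbitrary isomorphism $L_X^\dagger/L_Y\cong L_2/L_1$. In particular $L_1\subset L_2$ has colength one, as required.

*Symplectic and orthogonal cases.* Choose dual bases $e_j$ of $L_X$ and $f_j$ of $L_X^\dagger$ such that $L_Y$ has basis $zf_1,f_2,\dots,f_d$. The span of the $e_j,f_j$ with $j\ge2$ is unimodular and splits off from $L$. So assume $d=1$ and $\langle e,f\rangle=1$. Then $L$ is spanned by
$$e,\qquad\tilde w=w-\langle w,v\rangle e\quad(w\in L_1),\qquad f+v+ae,$$
for some $v\in V_B$ and $a\in B$. In the orthogonal case we may take $2a=-\langle v,v\rangle$. Note that $2$ is invertible in $B^+$.

Put $u=zv$ and $\alpha=za$, and let a bar denote reduction modulo $z$. We have
$$zf=z(f+v+ae)-\tilde u-z(a+\langle v,v\rangle)e,$$
and $a+\langle v,v\rangle=\pm a$. So $zf$ is a primitive vector of $L$ exactly when $u\in L_1$, $\alpha\in B^+$, and $(\bar u,\bar\alpha)$ is nowhere zero. Projecting $L\cap(V_B\oplus Y_B)$ to $V_B$ gives
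$$L_2=\{w+\beta v:\ w\in L_1,\ \beta\in B^+,\ \langle w,u\rangle\equiv\beta\alpha\bmod z\}.\tag{7}$$

Suppose $\bar u$ is nowhere zero. This is automatic in the orthogonal case, since $\langle u,u\rangle=-2z\alpha$. By (7),
$$L_1\cap L_2=\{w\in L_1:\langle w,u\rangle\equiv0\bmod z\},$$
and $(L_1+L_2)/L_1$ is the line generated by $v$. So $L_2$ has relative position $(1,0,\dots,0)$. The image of $L$ in $(V_B/L_1)\oplus Y_B$ defines an isomorphism
$$\gamma:L_X^\dagger/L_Y\cong(L_1+L_2)/L_1,\qquad f\mapsto v.$$

Conversely, given $L_2$ and $\gamma$, choose $v\in L_2$ lifting $\gamma(f)$ and put $a=-\langle v,v\rangle/2\in B^+$. By (7), the resulting lattice induces $L_2$ and $\gamma$. It is the only one. Indeed, any such lattice contains $e$, $L_1\cap L_2$ and $f+v$, and its intersection with $e^\perp$ is determined by integrality against $f+v$. So the fibre is the torsor of isomorphisms $\gamma$.

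On the locus $\bar u=0$ in the symplectic case, we may take $v=0$. Then $\alpha$ is a unit and $L_2=L_1$. The lattice $L$ is determined by $\bar\alpha$, that is, by an arbitrary isomorphism $L_X^\dagger/L_Y\cong L_Y^\dagger/L_X$. ∎

### 3.6 End of the proof of Proposition 3.1

Let $C=\mathrm{pr}_{2!}(\mathrm{pr}_1^*\sigma_1|_{\mathcal Z_0})$, a complex on $y_1$. By (5) and Lemma 3.4,
$$\Phi(I)=\langle T_1C|_{y_0},\rho_t^\vee\boxtimes\pi_2^\vee\rangle[1/\ell].$$
The operator $T_1$ acts only on the $\mathrm{GL}_d$ factor. By (a), it suffices to show that $C$ is admissible and that the $\pi_2$-isotypic summand of $C_{\mathbb Q}$ vanishes.

By Lemma 3.5, the cohomology sheaves of $h_!\Lambda$ on each cell are $\Lambda$ and $\Lambda(-1)$. In the minuscule cases, the constant sheaf is the Satake sheaf $\mathcal S$ of $T$, up to shift and twist.

In the symplectic case, the extension by zero from the open cell differs from a shift and twist of $\mathcal S$ by the stalk at the base point. Rationally, the Weil constituents of that stalk are twists of $\mathbf 1$. This follows by excision. The property holds for the total cohomology of $\mathcal S$, by geometric Satake. It also holds for the open cell, which is an affine line bundle over a projective space.

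As a sheaf in the variable $\mathcal X^\dagger$, the lattice $\rho_s$ becomes a lattice in its conjugate dual $\rho_{-s}$, by Gelfand–Kazhdan. Now push forward from $\mathcal H$ to $y_1\times\mathrm{Div}^1_E$, and then to $y_1$. The first step applies the two Hecke operators. The second takes continuous $W_E$-cohomology, by properness of $\mathrm{Div}^1_E$ and [FS, IV.7.1 and IX.2.3].

So $C$ is a finite iterated extension of shifts of complexes
$$R\Gamma\big(W_E,\ T_{\mathrm{std}^\vee}(\rho_{-s})|_{\mathcal O(-1/d)}\boxtimes D\big).\tag{8}$$
Here $D$ is a twist of $T\pi_1|_{V_2}$. In the symplectic case $D$ may also be $\pi_1$ tensored with a perfect complex whose rational constituents are twists of $\mathbf 1$.

The complexes (8) are admissible, by finiteness of Weil group cohomology. Rationalize them, and take the $\pi_2$-isotypic summand and invariants under an open pro-$p$ subgroup. By (F1) and (F2) for $\mathrm{GL}_d$, the coefficients are built from twists of $\varphi_\rho^\vee\otimes\kappa$, where $\kappa$ is a constituent of $K^+$.

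By hypothesis, $\kappa$ is not a twist of $\varphi_\rho$. So $H^0$ vanishes, and $H^2$ vanishes by local duality. Then $H^1$ vanishes because the Euler characteristic is zero. Hence $\Phi(I)=0$, and Proposition 3.1 follows. ∎

## 4. Proofs of Theorems A and B

Let $\varphi$ be supercuspidal, with $\mathrm{Std}\circ\varphi=\bigoplus_j\varphi_j$ and $d_j=\dim\varphi_j$.

**Step 1. For $\pi_1=\pi(\varphi,\varepsilon)$ and $\pi_2=\pi(\varphi,\varepsilon\chi_i)$, a twist of $\varphi_i$ occurs in $K^+$.**

Write $\varphi_i=\varphi_\rho$, form $\varphi'$ as in (M1), and put $\delta=\pi(\varphi',\varepsilon)$. By Casselman's criterion, $\delta$ is a proper subrepresentation of $\rho_1\rtimes\pi_1$. The same holds for every label $\varepsilon'$, so
$$\mathrm{Jac}\,\pi(\varphi',\varepsilon')=\rho_1\boxtimes\pi(\varphi,\varepsilon').$$

The functional $\lambda$ vanishes on properly induced representations. Indeed, $M_2$ is a maximal Levi subgroup. By cuspidal support, only $\rho_{\pm1}\rtimes\pi_2$ can contribute, and for these the two multiplicities are equal.

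Applying (H) to $\varphi$ and to $\varphi'$ gives
$$\mathrm{eu}(K)=\sum_{\chi_j=\chi_i}d_j,\qquad\lambda(T'\delta|_{V_2'})=2d_i+\sum_{\chi_j=\chi_i}d_j.$$
These numbers differ, so Proposition 3.1 proves the claim.

**Step 2. The Fargues–Scholze parameter of $\pi_1$ is $\varphi$.**

By Step 1 and (F2), $\mathrm{Std}\circ\varphi^{\mathrm{FS}}_{\pi_1}$ contains some $\varphi_i|\cdot|^{t_i}$ for each $i$. The only possible exception is when $G$ is symplectic, $\varphi_i=\mathbf 1$ and $\chi_i=1$. The $\varphi_i$ are distinct and unitary, so twists of different $\varphi_i$ are not isomorphic.

If there is no exception, these constituents exhaust the dimension. Conjugate self-duality then forces every $t_i=0$.

In the exceptional case, $\chi_i=1$ means that every other $d_j$ is even. The twists of these $\varphi_j$ leave room for one character. Self-duality again gives $t_j=0$, and the determinant shows that the character is trivial.

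Finally, a parameter of $G$ is determined by its composite with $\mathrm{Std}$ [GGP, Theorem 8.1].

**Step 3. Proof of Theorem B.**

Induct on $\dim V$. If $\pi$ is not a discrete series representation, its classical parameter is defined through induction from a proper Levi subgroup. Then (F1) and the induction hypothesis apply.

Let $\psi$ be discrete. The Grothendieck group is graded by Fargues–Scholze parameters, and the span of properly induced representations is a graded subspace. Discrete series are linearly independent modulo this span, by the orthogonality relations. The left side of (H) is homogeneous, so $\pi(\psi,\varepsilon\chi_i)$ has the same Fargues–Scholze parameter as $\pi(\psi,\varepsilon)$.

Since the $\chi_i$ generate $X^*(S_\psi)$, it suffices to treat one $\varepsilon$. If $\psi$ is supercuspidal, use Step 2. Otherwise use (M2), (F1) and induction. ∎

**Step 4. Proof of Theorem A.**

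By Step 2, (F3) applies. In particular,
$$T\pi_1\cong\bigoplus_j\mathrm{Act}_{\chi_j}\pi_1\boxtimes\varphi_j.$$
Each $\mathrm{Act}_{\chi_j}\pi_1$ is compact and indecomposable, hence a shift of an irreducible representation. If $\chi_i\ne1$, Step 1 shows that $\pi_2$ occurs in the summand $j=i$. Therefore
$$\mathrm{Act}_{\chi_i}\pi(\varphi,\varepsilon)\cong\pi(\varphi,\varepsilon\chi_i)[m]$$
for some integer $m$. This also holds trivially if $\chi_i=1$. Thus $K(\pi_1,\pi_2)$ is nonzero and concentrated in degree $-m$.

To show that $m=0$, forget the Weil action. Verdier duality commutes with $T$ [FS, IX.2.2], and the $!$- and $*$-extensions agree. So $K(\pi_1^\vee,\pi_2^\vee)$ is concentrated in degree $m$.

Let $\theta$ be the following automorphism of $\mathrm{Bun}_G$: negate the form in the symplectic case, pull back by $c$ in the unitary case, and take the identity in the orthogonal case. It preserves each basic stratum and sends irreducible representations to their contragredients [MVW, Chapter 4, II.1]. It commutes with $T$. In the unitary case it moves the leg from $x$ to $cx$, which gives an isomorphic functor. So $K(\pi_1^\vee,\pi_2^\vee)$ is also concentrated in degree $-m$, and $m=0$.

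By multiplicativity, $\mathrm{Act}_\chi\pi(\varphi,\varepsilon)\cong\pi(\varphi,\varepsilon\chi^{-1})$ for all $\chi$. Now (3) gives (1). ∎

## 5. Proof of Theorem C

Let $Z$ be the centre of $\widetilde G$, which is a torus, and put $H=\mathrm{Res}_{F/F_0}G\times Z$. Multiplication $\mathsf m:H\to\widetilde G$ is surjective, with kernel $Q\cong\mathrm{Res}_{F/F_0}\mathrm U_1$. Dually, the dual group of $\widetilde G$ is the kernel of $\widehat H\to\widehat Q$. With $\Gamma$ the Galois group of $F_0$, we have $\widehat Q^\Gamma=\{\pm1\}$.

The map $\mathsf m:\mathrm{Bun}_H\to\mathrm{Bun}_{\widetilde G}$ is a torsor under $\mathrm{Bun}_Q$ [FS, III.2.10], and $\mathrm{Bun}_Q$ has two points. So above a basic stratum $b$ there are two possibilities:

- two strata, whose automorphism groups surject onto $\widetilde G_b(F_0)$;
- one stratum, whose automorphism group has image of index two.

Thus the pullback of an irreducible representation is semisimple of length at most two. Since $\mathsf m$ identifies corresponding Schubert varieties, base change gives
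$$\mathsf m^*T_r\cong T_r\mathsf m^*\tag{9}$$
for representations $r$ of $\widehat H\rtimes W_{F'}$; see the proof of [FS, IX.6.1].

The parameter $\tilde\varphi$ induces a parameter $\varphi_H$ of $H$. This consists of a supercuspidal parameter $\varphi$ of $G$ and a character $\omega$ of $Z(F_0)$. Its centralizer is $S_H=S_\varphi\times\widehat Z^\Gamma$. The group $S=S_{\tilde\varphi}$ is the kernel of a character $\nu:S_H\to\widehat Q^\Gamma$.

For $\xi\in X^*(S_H)$, let $\pi_\xi$ be $\pi(\varphi,\xi|_{S_\varphi})\boxtimes\omega$, placed on the basic stratum determined by $\xi$. Theorem A, with the compatibilities for products, Weil restriction and tori [FS, IX.6], gives (1) for $\pi_\xi$ when $r=r_1\boxtimes\zeta$. Here $r_1$ is a representation of the factor $\widehat G$ at the given embedding of $F$, and $\zeta$ is a character of $\widehat Z$.

**Lemma 5.1.** The irreducible representations on basic strata with Fargues–Scholze parameter $\tilde\varphi$ can be indexed uniquely as $\tilde\pi_\tau$, for $\tau\in X^*(S)$, so that
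$$\mathsf m^*\tilde\pi_\tau\cong\bigoplus_{\xi|_S=\tau}\pi_\xi.$$

*Proof.* By (F1) and Theorem B, the constituents of such a pullback have the form $\pi_\xi$. Apply (9) to the coordinate character of $\widehat Q$ at the given embedding. It is trivial on the dual group of $\widetilde G$ and restricts to $\nu$ on $S_H$. So the set of $\xi$ that occur is stable under multiplication by $\nu$.

Conversely, each $\pi_\xi$ is trivial on $Q(F_0)$, by compatibility with central characters. So it occurs in the pullback of some irreducible $\tilde\pi$, whose parameter lifts $\varphi_H$.

The classes of lifts of $\varphi_H$ form a torsor under $\widehat Q^\Gamma/\nu(S_H)$. The action is by twisting with the image of $\widehat Q^\Gamma$ under the boundary map to $H^1(W_{F_0},Z(\widehat{\widetilde G}))$. Let $\eta$ be the character of $\widetilde G_b(F_0)$ so attached to $-1$. It is trivial on the image of the automorphism groups upstairs.

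If $\nu\ne1$, the lift is unique and $\mathsf m^*\tilde\pi=\pi_\xi\oplus\pi_{\xi\nu}$. This determines $\tilde\pi$: either the automorphism groups surject, or $\tilde\pi$ is induced from the subgroup of index two.

If $\nu=1$, then $\tilde\pi$ and $\tilde\pi\otimes\eta$ have different parameters. So the index is two and $\mathsf m^*\tilde\pi=\pi_\xi$ is irreducible. Exactly one of its two extensions has parameter $\tilde\varphi$. ∎

In the setting of [BMN], $\nu$ is the determinant on $S_\varphi$ and is nontrivial. These are then the packets and labels defined there.

It remains to treat all $r$. By (F3), the component of $\tilde\varphi$ in the stack of parameters is $[\mathbb G_m/S']$. Here $\mathbb G_m$ parametrizes unramified twists, and $S'$ is the group of elements conjugating $\tilde\varphi$ to such a twist.

The group $S'$ lies in $S_\varphi\times\widehat Z$, so it is diagonalizable. The quotient $S'/S$ is finite and acts freely on $\mathbb G_m$. Thus the component is an $S$-gerbe over $\mathrm{Spec}\,\mathcal R$, where $\mathcal R$ is a Laurent polynomial ring in one variable.

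Each $\chi\in X^*(S)$ extends to $S'$ and defines a line bundle $\mathcal L_\chi$ on this gerbe. It is unique up to isomorphism because $\mathrm{Pic}\,\mathcal R=0$. So its spectral action $\mathrm{Act}_\chi$ is multiplicative in $\chi$.

The vector bundle attached to $r$ decomposes as $\bigoplus_\chi\mathcal L_\chi\otimes_{\mathcal R}\mathcal M_\chi$. Here $\mathcal M_\chi$ is a free $\mathcal R$-module with Weil action, whose fibre at $\tilde\varphi$ is $\mathrm{Hom}_S(\chi,r\circ\tilde\varphi)$. Since $\mathcal R$ acts on $\tilde\pi_\tau$ through this point,
$$H^j(T_r\tilde\pi_\tau)\cong\bigoplus_\chi H^j(\mathrm{Act}_\chi\tilde\pi_\tau)\boxtimes\mathrm{Hom}_S(\chi,r\circ\tilde\varphi).\tag{10}$$

Apply (9) and (10) to $r=\mathrm{Std}\boxtimes1$ and compare the $\varphi_i$-isotypic parts for $W_E$. Also apply them to $r=1\boxtimes\zeta$. For $\chi=\chi_i|_S$ or $\chi=\zeta|_S$, we find that $\mathrm{Act}_\chi\tilde\pi_\tau$ lies in degree zero and has the same pullback as $\tilde\pi_{\tau\chi^{-1}}$. Its constituents have parameter $\tilde\varphi$, so Lemma 5.1 gives
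$$\mathrm{Act}_\chi\tilde\pi_\tau\cong\tilde\pi_{\tau\chi^{-1}}.$$
These characters generate $X^*(S)$, so this holds for every $\chi$. Then (10) gives (1), and hence (2). ∎
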